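\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{Diag}}
\newcommand{\Pois}{\operatorname{Pois}}
\allowdisplaybreaks[2]
\title{Exact constants for random matching in two and three dimensions}
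\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Two independent samples of $n$ uniform points on a flat torus are matched
so as to minimize the sum of squared distances. The expected cost is
$(\log n)/(2\pi)$ plus a constant in two dimensions, and a constant times
$n^{1/3}$ in three, up to lower-order terms. We determine both constants,
which had been estimated only by simulation. The universal part of the
two-dimensional constant is $(\gamma+2\log2\pi)/(2\pi)$, where $\gamma$ is
Euler's constant. The three-dimensional constant, and the limiting law of
a matched edge, are given by the ground state of an explicit quartic
oscillator.

These results follow from an exact dimensional reduction. We show that
the optimal cost of quadratic matching in dimension $d$ is the free energy
of a two-species hard-core gas in dimension $d-2$. The reduction rests on
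a differential identity for the volume of the dual polytope of the
assignment problem, and it holds in every dimension $d\ge2$. It also
solves partial matching in the plane: when a pair earns $\lambda$ minus its
squared length, the fraction of unit-intensity Poisson points left unmatched
is exactly $1/(1+\pi\lambda)$.
\end{abstract}

\section{Introduction}
Let $X_1,\dots,X_n$ (the \emph{sources}) and $Y_1,\dots,Y_n$ (the
\emph{targets}) be independent uniform points of the unit torus
$\T^d=\R^d/\Z^d$. The \emph{mean matching cost} is
\[
 C_n^{(d)}=\E\min_{\sigma\in S_n}\sum_i\dist(X_i,Y_{\sigma(i)})^2 .
\]
In dimension one the optimal matching is monotone, so the cost can be
computed. If the $n^2$ squared distances are replaced by independent
exponential variables, the mean cost tends to $\pi^2/6$~\cite{MP,Aldous}.
For $d\ge2$, the asymptotics of $C_n^{(d)}$ contain a constant that
depends on how the points are matched at the scale of their spacing.
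To our knowledge it has not been evaluated in any dimension. The aim of
this paper is to evaluate it for $d=2$ and $d=3$.

\subsection{The constants left open by statistical physics}
Caracciolo, Lucibello, Parisi, and Sicuro~\cite{CLPS} linearized the
matching problem and predicted
\begin{equation}\label{eq:prediction}
 C_n^{(2)}=\frac{\log n}{2\pi}+\text{constant}+o(1),\qquad
 C_n^{(d)}\sim\beta_d\,n^{1-2/d}\quad(d\ge3).
\end{equation}
Linearization requires a cutoff at the spacing of the points, so it does
not give either constant. Their simulations gave $0.1332(5)$ for the
first, and $\beta_3=0.66251(2)$.

The dependence of the two-dimensional constant on geometry is now
understood. Let $\Omega$ be a compact connected surface of unit area,
possibly with smooth boundary or convex corners. Let $\zeta_j$ be the
positive eigenvalues of its Neumann Laplacian, and set
\begin{equation}\label{eq:h}
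 h_\Omega=\lim_{t\downarrow0}\Bigl\{\sum_j\frac{e^{-t\zeta_j}}{\zeta_j}
                 -\frac1{4\pi}\log\frac1t\Bigr\}.
\end{equation}
Xu~\cite[Corollary~2]{Xu} proved a conjecture of Benedetto et
al.~\cite{BCCDS}: there is a number $\beta$, independent of $\Omega$, such
that the mean cost for uniform samples on $\Omega$ is
\begin{equation}\label{eq:Xu}
 C_n^\Omega=\frac{\log n}{2\pi}+\beta+2h_\Omega+o(1).
\end{equation}
The same $\beta$ enters the formulas of~\cite{Xu} for nonuniform and for
distinct sampling distributions. It is the one term in those formulas
that is left unevaluated. In~\cite{BCCDS} it is normalized as
$c_*=\beta/2-\gamma/(4\pi)$ and estimated as $c_*=0.29258(2)$.

\subsection{Main results}
Our first result gives the two-dimensional constant in closed form.

\begin{theorem}[Two dimensions]\label{thm:two}
As $n\to\infty$,
\[
 C_n^{(2)}=\frac{\log n}{2\pi}
   +\frac1\pi\Bigl(\gamma+\log\frac{2\pi^{3/2}}{\Gamma(1/4)^2}\Bigr)+o(1).
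\]
The universal constant in \eqref{eq:Xu} is
\[
 \beta=\frac{\gamma+2\log2\pi}{2\pi},\qquad\text{equivalently}\qquad
 c_*=\frac{\log2\pi}{2\pi}.
\]
\end{theorem}

All the bipartite mean-cost formulas of~\cite{Xu} thus become explicit.
The constant term on the torus is $0.13095\ldots$, and
$c_*=0.29250\ldots$. The fitted values quoted above differ from these
by $2\cdot10^{-3}$ and $7\cdot10^{-5}$, a few times their stated errors.

In three dimensions the answer comes from the operators
\begin{equation}\label{eq:oscillator}
 \mathsf H_\alpha=-\frac{d^2}{du^2}+\frac14(u^2+\alpha)^2+3u
 \quad\text{on }L^2(\R),\qquad\alpha\ge0.
\end{equation}
There is exactly one $\alpha_\star>0$ for which the lowest eigenvalue of
$\mathsf H_{\alpha_\star}$ is zero (Lemma~\ref{lem:f}). Let $\Psi>0$ be
the corresponding eigenfunction, and put
\begin{equation}\label{eq:f}
 F(u)=e^{-u^3/6-\alpha_\star u/2}\,\Psi(u),\qquad f=F''.
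\end{equation}
Let $\Delta_n$ be $n^{1/3}$ times the shortest vector from $X_1$ to its
partner in the optimal matching on $\T^3$.

\begin{theorem}[Three dimensions]\label{thm:three}
We have
\[
 \beta_3=\lim_{n\to\infty}n^{-1/3}C_n^{(3)}=\pi^{-2/3}\alpha_\star .
\]
Moreover, $\Delta_n$ converges in law to a rotation-invariant vector
$\Delta$. For every unit vector $v$, the variable $\pi^{1/3}\Delta\cdot v$
has density proportional to $f(u)f(-u)$.
\end{theorem}

Numerical integration of the eigenvalue equation, which is not part of
the proof, gives $\alpha_\star\approx1.42112$ and $\beta_3\approx0.66252$.
This agrees with the simulated value $0.66251(2)$.

The formula for $\beta_3$ is a special case of a formula valid in every
dimension. Let $(b_j,t_j)$ be a Poisson process of intensity $\pi$ on
$\R^{d-2}\times(0,\infty)$, and let
\[
 H(x)=\min_j\{t_j+|b_j-x|^2\},\qquad x\in\R^{d-2}.
\]

\begin{theorem}[Dimensional reduction of the matching constant]\label{thm:all}
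For every $d\ge3$,
\[
 \beta_d=\lim_{n\to\infty}n^{2/d-1}C_n^{(d)}
 =\lim_{\ell\to\infty}\frac1{\pi\ell^{d-2}}
   \log\E\exp\Bigl(\pi\int_{[0,\ell]^{d-2}}H(x)\,dx\Bigr).
\]
\end{theorem}

The right-hand side is a free energy in dimension $d-2$, and no matching
appears in it. We do not evaluate it for $d\ge4$.

Our last result solves partial matching in the plane.

\begin{theorem}[Partial matching in the plane]\label{thm:partial}
Let sources and targets be independent Poisson processes on $[0,L]^2$
with intensities $\rho_1,\rho_2>0$. Fix $\lambda>0$, and choose disjoint
pairs $(x,y)$ maximizing the sum of $\lambda-|x-y|^2$. As $L\to\infty$,
the expected number of pairs per unit area tends to $m(\lambda)$, where
\[
 m'=\pi(\rho_1-m)(\rho_2-m),\qquad m(0)=0.
\]
In particular, for $\rho_1=\rho_2=1$ the unmatched fraction is
$1/(1+\pi\lambda)$.
\end{theorem}

\subsection{Relation to prior work}
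After Ajtai, Koml\'os, and Tusn\'ady~\cite{AKT} found the order of the
planar cost, Ambrosio, Stra, and Trevisan~\cite{AST} proved the leading
coefficient in~\eqref{eq:prediction}. Recent work identifies the leading
coefficient for all power costs~\cite{AGGT} and the fluctuations of the
semidiscrete cost~\cite{FM}. These quantities are governed by scales much
larger than the spacing of the points. The constants studied here are not,
and the known results about them are existence theorems: \cite{Xu} for
$\beta$, and Goldman and Trevisan~\cite{GT} for $\beta_d$ on the cube.
Independence of boundary conditions is studied in~\cite{GHT,HW}.
By~\cite[Appendix~A.2]{Xu}, which builds on~\cite{GHT}, the cube and its
boundary relaxation have the same bipartite constant for $d\ge3$. The torus
cost lies between those two costs, so our $\beta_d$ is also the constant
for the cube.

Dimensional reduction by two was discovered by Parisi and
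Sourlas~\cite{PS} for random field equations; see~\cite{KLP,ADG} for
rigorous versions and~\cite{Cardy} for fluids in random media. The closest
precedent for our method is the theorem of Brydges and Imbrie~\cite{BI},
which relates branched polymers to a hard-core gas at negative activity.
Our inversion formula~\eqref{eq:inversion} uses the Gaussian integral
behind their forest--root formula. The idea of reducing dimension in a
confined system, at the price of an exponential weight, appears
in~\cite{ADG}. What is new here is that an optimal assignment satisfies
such a reduction, with a gas at positive activity. The gas is of
Widom--Rowlinson type~\cite{WR}.

Several other ingredients are borrowed. Spanning trees in the assignment
problem are studied in~\cite{CSS}. The parametrization by extremal dual
solutions and rooted forests in Appendix~\ref{app:forest} is a
partial-matching version of the charts of Mordant~\cite{Mordant}.
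Approaching perfect matching through a penalty for unmatched points
follows W\"astlund~\cite{Wastlund}. We use the averaging identity
of~\cite{Xu} and the linearization idea of~\cite{CLPS,AST}. Describing an
envelope of parabolas by a jump process is in the spirit of
Groeneboom~\cite{Groeneboom}.

\subsection{Key ideas: dual variables as a gas}
The dual variables of an assignment problem satisfy one inequality for
each source--target pair. We read these inequalities as a hard-core
interaction between two species of particles, with the dual variables as
heights.

\paragraph{The matching-to-gas reduction.}
The partition function of this gas is built from the volume of the dual
polytope. We show that an explicit differential operator, the determinant
of a quadratic form, turns this volume into a generating function for the
size of the optimal matching. For quadratic cost, the same operator is
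inverted by integrating over two coordinates of every point, since a
Gaussian integral over two coordinates is the reciprocal of a determinant.
Two spatial dimensions therefore cancel exactly
(Theorem~\ref{thm:gas}).

\paragraph{The perfect-to-partial reduction.}
That identity concerns partial matching. To reach perfect matching with
additive $o(1)$ error, we give the sources uniformly distributed budgets.
This adds a quadratic term to the dual problem. The term leaves short
scales unchanged, and its effect on long scales can be computed by
linearization (Theorem~\ref{thm:perfect}).

\paragraph{Evaluating the gas.}
For $d=2$ the gas lives on a single point, and its partition function is
a Gaussian integral. For $d=3$ it lives on a line, and its transfer operator
leads to a third-order differential equation. That equation can be
integrated once, which produces~\eqref{eq:oscillator}.

\subsection{Organization and notation}
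Sections~\ref{sec:gas} and~\ref{sec:perfect} prove the two reductions and
Theorem~\ref{thm:partial}. Section~\ref{sec:constants} proves
Theorems~\ref{thm:two} and~\ref{thm:all}, and Section~\ref{sec:line} proves
Theorem~\ref{thm:three}. The appendices contain the proof of the
differential identity and three transport estimates.

We write $[m]=\{1,\dots,m\}$. For a matrix $\xi$, the row and column sums
are $\xi_{i\bullet}$ and $\xi_{\bullet j}$, and $\xi_{IJ}$ is the submatrix
with rows $I$ and columns $J$. Constants $c,C$ may change from line to line
and may depend on $d$. We set $C_0^{(d)}=0$.

\section{Matching-to-gas reduction}\label{sec:gas}
In this section every source--target pair has a real \emph{gain}. A
\emph{matching} is any set of disjoint pairs, and it is \emph{optimal} if
its total gain is maximal. We write $G$ for the maximal gain and $K$ for
the least number of pairs in an optimal matching.

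We will repeatedly use the following \emph{cutting estimate}. Suppose all
gains are at most $R>0$ and are negative beyond distance $r$. Deleting a
point changes $G$ by at most $R$. Splitting a region into pieces and
forbidding pairs between different pieces lowers $G$ by at most $R$ times
the number of sources within distance $r$ of another piece. For stationary
Poisson points and translation-invariant gains, tiling by cubes shows that
$\E G$ per unit volume has a limit, the \emph{gain density}. The limit is
attained with error $O(1/L)$ on tori of side $L$, and on boxes of any
orientation whose sides are at least $L$.

Let $(\cA_1,\mu_1)$ and $(\cA_2,\mu_2)$ be finite measure spaces of
\emph{marks}, and let $w:\cA_1\times\cA_2\to\R$ be measurable and bounded
above. The \emph{gas} consists of independent Poisson processes $(a_i,s_i)$
on $\cA_1\times(0,\infty)$ and $(b_j,t_j)$ on $\cA_2\times(0,\infty)$, with
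intensities $\pi\mu_1\otimes ds$ and $\pi\mu_2\otimes dt$. Its partition
function is
\[
 Z(w)=\PP\{s_i+t_j\ge w(a_i,b_j)\text{ for all }i,j\}.
\]

\begin{theorem}[Matching-to-gas reduction]\label{thm:gas}
Let sources $(x,a)\in\R^2\times\cA_1$ and targets
$(y,b)\in\R^2\times\cA_2$ be independent Poisson processes with intensities
$dx\otimes\mu_1$ and $dy\otimes\mu_2$. Give each pair the gain
$w(a,b)-|x-y|^2$. Then the gain density per unit area equals
$-\pi^{-1}\log Z(w)$.
\end{theorem}

\subsection{An exact identity for confined matching}
Fix $R>\max\{0,\sup w\}$ and $A>1$, and set
\[
 Q(x,y)=A|x|^2+A|y|^2-2x\cdot y=|x-y|^2+(A-1)(|x|^2+|y|^2).
\]
If we use $Q$ as the cost, only points in the disc
$B=\{x:(A-1)|x|^2\le R\}$ can be matched.

\begin{proposition}[Confined identity]\label{prop:exact}
Let the sources and targets have intensities $A\,dx\otimes\mu_1$ and
$A\,dy\otimes\mu_2$, and let the gain be $w(a,b)-Q(x,y)$. Then
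\[
 \E A^{-2K}=Z(w).
\]
\end{proposition}

The proof uses a deterministic identity. For an $m\times n$ gain matrix
$W$, define
\begin{align*}
 V(W)&=\operatorname{Leb}\{(s,t)\in[0,R]^m\times[0,R]^n:
                      s_i+t_j\ge W_{ij}\text{ for all }i,j\},\\
 \Phi(W)&=\sum_{I\subset[m],\,J\subset[n]}
                 (-1)^{m+n-|I|-|J|}A^{-2K(W_{IJ})},\\
 \cD(\xi)&=\det\begin{pmatrix}A\diag(\xi_{i\bullet})&-\xi\\
                 -\xi^{\mathsf T}&A\diag(\xi_{\bullet j})\end{pmatrix}.
\end{align*}
Let $\cD(\partial)$ be the operator obtained by substituting
$\partial/\partial W_{ij}$ for $\xi_{ij}$. Put
$\cO=\{W:W_{ij}<R\text{ for all }i,j\}$.

\begin{lemma}[Differential identity]\label{lem:diff}
For $m,n\ge1$, we have $\cD(\partial)V=A^{m+n}\Phi$ as distributions on $\cO$.
\end{lemma}

For $m=n=1$, we have $V=R^2-W_+^2/2$ and $\cD(\xi)=(A^2-1)\xi^2$, and both
sides equal $(1-A^2)\1_{\{W>0\}}$. The general case is proved in
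Appendix~\ref{app:forest}.

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
Set
\[
 V^\circ(W)=\sum_{I,J}(-R)^{m+n-|I|-|J|}V(W_{IJ}).
\]
Write $Q_{x,y}$ for the matrix with entries $Q(x_i,y_j)$. We claim that,
for every $W\in\cO$,
\begin{equation}\label{eq:inversion}
 V^\circ(W)=\Bigl(\frac A\pi\Bigr)^{m+n}
       \int_{B^m\times B^n}\Phi(W-Q_{x,y})\,dx\,dy .
\end{equation}
If $m=n=0$, both sides equal one. If exactly one of $m,n$ is zero, both
vanish. So let $m,n\ge1$.

If some row or column of $W$ is negative, the terms with and without it
cancel, and $V^\circ(W)=\Phi(W)=0$. Also, $\cD(\xi)=0$ when a row or column
of $\xi$ is zero. Hence every monomial of $\cD$ contains a variable from
each row and each column, and $\cD(\partial)$ annihilates $V(W_{IJ})$
unless $I=[m]$ and $J=[n]$. By Lemma~\ref{lem:diff},
$\cD(\partial)V^\circ=A^{m+n}\Phi$ on $\cO$.

Let $\mathcal E$ be the image of $\pi^{-(m+n)}dx\,dy$ under the proper map
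$(x,y)\mapsto Q_{x,y}$. It is a homogeneous Radon measure supported on
nonnegative matrices. For $\xi$ with positive entries,
$\sum\xi_{ij}Q(x_i,y_j)$ is a sum of two copies of the positive quadratic
form whose determinant is $\cD(\xi)$, one for each coordinate of $\R^2$.
Therefore
\[
 \int e^{-\langle\xi,U\rangle}\,\mathcal E(dU)=\frac1{\cD(\xi)} .
\]
By uniqueness of Laplace transforms, $\cD(\partial)\mathcal E=\delta_0$.

Let $V^\circ_\delta$ and $\Phi_\delta$ be mollifications at a small scale
$\delta$. By the cancellation above, the support of the smooth function
$U\mapsto V^\circ_\delta(W-U)$ meets the support of $\mathcal E$ in a
compact set. We may therefore test $\cD(\partial)\mathcal E=\delta_0$
against it, obtaining
\[
 V^\circ_\delta(W)=A^{m+n}\int\Phi_\delta(W-U)\,\mathcal E(dU).
\]
The function $V^\circ$ is continuous. The function $\Phi$ is bounded, and
it is locally constant off the hyperplanes where two matchings have equal
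gain. For almost every $(x,y)$, the matrix $W-Q_{x,y}$ avoids these
hyperplanes, because the costs of two distinct matchings differ by a
nonconstant polynomial. Dominated convergence gives~\eqref{eq:inversion};
the integrand vanishes if some point lies outside $B$.

Now take $W_{ij}=w(a_i,b_j)$, integrate~\eqref{eq:inversion} against
$\pi^{m+n}\mu_1^{\otimes m}\otimes\mu_2^{\otimes n}/(m!\,n!)$, and sum over
$m,n\ge0$. All sums converge absolutely. With
$M=\mu_1(\cA_1)+\mu_2(\cA_2)$, summing over the deleted indices turns the
left side into
\[
 e^{-\pi RM}\sum_{m,n}\frac{\pi^{m+n}}{m!\,n!}
        \int V(W)\,d\mu_1^{\otimes m}d\mu_2^{\otimes n}.
\]
This is $Z(w)$, since particles of height above $R$ violate no constraint.
In the same way the right side becomes
\[
 e^{-A|B|M}\sum_{m,n}\frac{A^{m+n}}{m!\,n!}
   \int\!\!\int_{B^m\times B^n}A^{-2K(W-Q_{x,y})}\,dx\,dy\,
        d\mu_1^{\otimes m}d\mu_2^{\otimes n}=\E A^{-2K}.\qedhere
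\]
\end{proof}

\subsection{Removing the confinement}
\begin{proof}[Proof of Theorem~\ref{thm:gas}]
Let $\mathsf g(\theta)$ be the gain density with $w$ replaced by
$w+\theta$, and let $\mathsf g_L(\theta)$ be the expected gain per unit area
in a square of side $L$. These functions are Lipschitz and vanish for
$\theta\le-R$. Also $|\mathsf g_L-\mathsf g|\le C/L$ for $\theta\le1$.

Take $A=1+\varepsilon$, and let $G_\varepsilon(\theta)$ be the optimal gain
in the confined problem for $w+\theta$. We show that, for $|\theta|\le1$,
\begin{equation}\label{eq:lln}
 \varepsilon G_\varepsilon(\theta)\longrightarrow
 \int_{\R^2}\mathsf g(\theta-2|z|^2)\,dz
 =\frac\pi2\int_{-\infty}^\theta\mathsf g
 \quad\text{in probability as }\varepsilon\downarrow0.
\end{equation}
Only points in a disc of area $O(1/\varepsilon)$ matter. Fix $L$ and make
three changes. Thin both processes by the factor $1/A$. Cut the plane into
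squares of side $L$. In the square with center $z$, replace
$\varepsilon(|x|^2+|y|^2)$ by $2\varepsilon|z|^2$. The expected absolute
changes in the gain are $O(1)$, $O(1/(\varepsilon L))$, and
$O(L/\sqrt\varepsilon)$, respectively.

What remains is a sum of $O(1/(\varepsilon L^2))$ independent terms, each of
variance $O(L^4)$. Multiplied by $\varepsilon$, it has vanishing variance,
and its mean is a Riemann sum for $\int\mathsf g_L(\theta-2|z|^2)\,dz$.
Letting $\varepsilon\downarrow0$ and then $L\to\infty$ proves~\eqref{eq:lln}.

The number $K$ of pairs at $\theta=0$ satisfies
$G_\varepsilon(\theta)\ge G_\varepsilon(0)+\theta K$ for both signs of
$\theta$. The limit in~\eqref{eq:lln} is differentiable, so
$\varepsilon K\to\frac\pi2\mathsf g(0)$ in probability. By
Proposition~\ref{prop:exact} and bounded convergence,
$Z(w)=\E(1+\varepsilon)^{-2K}\to e^{-\pi\mathsf g(0)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partial}]
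Let $\cA_1,\cA_2$ be single points of masses $\rho_1,\rho_2$, and let
$w=\lambda$. Then $Z=Z(\lambda)$ is the probability that the sum of two
independent exponential variables, of rates $\pi\rho_1$ and $\pi\rho_2$,
exceeds $\lambda$. Hence
\[
 Z''+\pi(\rho_1+\rho_2)Z'+\pi^2\rho_1\rho_2Z=0,\qquad Z(0)=1,\quad Z'(0)=0.
\]
The expected gain is convex in $\lambda$, and the expected number of pairs
is a subgradient. So the density of pairs converges to $m=-Z'/(\pi Z)$,
which satisfies the stated equation.
\end{proof}

\subsection{Higher dimensions}
For $d\ge3$ we treat the last $d-2$ coordinates as marks. With the law of
the edges in view, we allow the cost
\[
 c_\omega(z)=|z'|^2+\omega(z''),\qquad z=(z',z'')\in\R^2\times\R^{d-2},
\]
where $\omega$ is continuous and $\omega(u)-|u|^2$ is bounded. Take
unit-intensity Poisson sources and targets in $\R^d$, with gain
$\lambda-c_\omega(y-x)$. Define the \emph{truncated cost}
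$\mathsf b_\omega(\lambda)$ as $\lambda$ minus the gain density. For the
process $(b_j,t_j)$ of Theorem~\ref{thm:all}, put
$H_\omega(x)=\min_j\{t_j+\omega(b_j-x)\}$. We omit the subscript when
$\omega(u)=|u|^2$.

\begin{proposition}\label{prop:sup}
With both sides allowed to be infinite,
\[
 \sup_{\lambda>0}\mathsf b_\omega(\lambda)
 =\lim_{\ell\to\infty}\frac1{\pi\ell^{d-2}}
    \log\E\exp\Bigl(\pi\int_{[0,\ell]^{d-2}}H_\omega\Bigr).
\]
\end{proposition}
\begin{proof}
Let $p_\ell(\lambda)$ be the expression under the limit with $H_\omega$
replaced by $\min\{H_\omega,\lambda\}$. Apply Theorem~\ref{thm:gas} with
Lebesgue measure on $\cA_1=\cA_2=[0,\ell]^{d-2}$ and
$w(a,b)=\lambda-\omega(b-a)$. Conditioning on the points $(b_j,t_j)$ gives
\[
 Z(w)=\E\exp\Bigl(-\pi\int_{[0,\ell]^{d-2}}(\lambda-\widetilde H_\omega)_+\Bigr),
\]
where $\widetilde H_\omega$ uses only the points with $b_j$ in the cube.
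The functions $\min\{\widetilde H_\omega,\lambda\}$ and
$\min\{H_\omega,\lambda\}$ are bounded, and they agree except within a fixed
distance of the boundary. The cutting estimate therefore gives
$\mathsf b_\omega(\lambda)=\lim_\ell p_\ell(\lambda)$.

The function $H_\omega$ decreases when points are added. The Harris--FKG
inequality for Poisson processes~\cite[Chapter~20]{LP} says that bounded
decreasing functionals are positively correlated. Splitting a cube into
$k^{d-2}$ subcubes thus gives $p_{k\ell}(\lambda)\ge p_\ell(\lambda)$, and so
$p_\ell(\lambda)\le\mathsf b_\omega(\lambda)$ for every $\ell$. By monotone
convergence in $\lambda$,
\[
 p_\ell(\infty)\le\sup_\lambda\mathsf b_\omega(\lambda)
   \le\liminf_{\ell'\to\infty}p_{\ell'}(\infty)\qquad\text{for every }\ell .\qedhere
\]
\end{proof}

\section{Perfect-to-partial reduction}\label{sec:perfect}
This section compares perfect matching with the following \emph{budget
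problem} in $\R^d$, $d\ge2$. The targets are Poisson with unit intensity.
The sources $(x,a)$ are Poisson on $\R^d\times[0,2\lambda]$ with intensity
$dx\,da/\lambda$. A pair has gain $a-|x-y|^2$. Let $\mathsf e(\lambda)$ be
$3\lambda/2$ minus the gain density. On the side of perfect matching, put
\[
 c_L=L^{2-d}\,\E C_N^{(d)},\qquad N\sim\Pois(L^d).
\]

\begin{theorem}[Perfect-to-partial reduction]\label{thm:perfect}
Let $M=(\log L)^2$, $\lambda=L^2/M^2$, and $L\to\infty$. For $d=2$,
\[
 c_L=\mathsf e(\lambda)+2\sum_{j\in\Z^2\setminus\{0\}}
   \Bigl(\frac1{4\pi^2|j|^2}-\frac1{4\pi^2|j|^2+2M^2}\Bigr)+o(1).
\]
For $d\ge3$, we have $c_L=\mathsf e(\lambda)+o(1)$ and
$c_L\to\sup_{\lambda'>0}\mathsf b(\lambda')$.
\end{theorem}

\subsection{Passing to a continuous source}
Let $\T_L=\R^d/L\Z^d$, and write $\langle\cdot\rangle$ for the average over
$\T_L$. Let $\nu=\sum_jE_j\delta_{Y_j}$, where the $Y_j$ form a
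unit-intensity Poisson process on $\T_L$ and the $E_j$ are independent
mean-one exponential variables. Set
\[
 \bar\nu=L^{-d}\nu(\T_L),\qquad D=L^{-d}W_2^2(\bar\nu\,dx,\nu),\qquad
 \Xi=D+L^2(\bar\nu-1)^2,
\]
where $W_2^2$ is the quadratic transport cost between measures of equal mass.

A \emph{plan} is a measure $\varpi$ on $\T_L\times\T_L$ with first marginal
$\rho\,dx$, for some $\rho\ge0$, and second marginal $\varpi_2\le\nu$. For
$m\ge0$, $\kappa>0$, and $\tau\in(0,\infty]$, define
\[
 \cJ(m,\kappa,\tau)=L^{-d}\min_\varpi\Bigl\{\int\dist^2d\varpi
   +\frac1{2\kappa}\int(\rho-m)^2dx+\tau\,(\nu-\varpi_2)(\T_L)\Bigr\}.
\]
The next two lemmas are proved in Appendix~\ref{app:inputs}.

\begin{lemma}[Duality]\label{lem:dual}
The number $L^d\cJ(m,\kappa,\tau)$ is the maximum of
\[
 \int\Bigl(m\phi-\frac\kappa2\phi^2\Bigr)dx+\int\psi\,d\nu
 \quad\text{subject to}\quad\phi(x)+\psi(Y_j)\le\dist(x,Y_j)^2,\quad\psi\le\tau.
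\]
A plan and a feasible pair $(\phi,\psi)$ are optimal if $\rho=m-\kappa\phi$,
if $\phi+\psi=\dist^2$ almost everywhere for $\varpi$, and if $\psi=\tau$ on
the support of $\nu-\varpi_2$. There are optimizers with these properties
for which
\[
 \phi=\min\Bigl\{m/\kappa,\ \min_j[\dist(\cdot,Y_j)^2-\psi(Y_j)]\Bigr\}
\]
and $\varpi$ is induced by the map $x\mapsto x-\frac12\nabla\phi(x)$.
\end{lemma}

\begin{lemma}[Averaging and moments]\label{lem:average}
We have $c_L=\E D$, and $\E\,\Xi^2\le C(\log L)^2$ for $L\ge2$. For fixed
$\lambda$,
\begin{align}
 \mathsf e(\lambda)&=\lim_{L\to\infty}\mathsf e_L(\lambda),\qquad
   \text{where }\mathsf e_L(\lambda)=\E\cJ(1,1/\lambda,\lambda),\label{eq:budget}\\
 \mathsf b(2\lambda)&=\lim_{L\to\infty}L^{-d}\,\E\min_{\varpi:\,\rho\le1}
   \Bigl\{\int\dist^2d\varpi+\lambda\int(1-\rho)\,dx
                +\lambda(\nu-\varpi_2)(\T_L)\Bigr\}.\label{eq:hard}
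\end{align}
\end{lemma}

\subsection{Comparing volumes}
The budget problem is insensitive to scales much larger than $\sqrt\lambda$.

\begin{lemma}\label{lem:volume}
If $L'\ge L\ge\sqrt\lambda$, then
$|\mathsf e_L-\mathsf e_{L'}|\le C(\sqrt\lambda/L)\max\{\mathsf e_L,\mathsf e_{L'}\}$,
where both costs are evaluated at $\lambda$.
\end{lemma}
\begin{proof}
Take optimizers $(\varpi,\phi,\psi)$ on $\T_L$ and $(\varpi',\phi',\psi')$ on
$\T_{L'}$ from Lemma~\ref{lem:dual}. For both of them, $|\phi|\le\lambda$
and $0\le\rho\le2$, and transport distances are at most $\sqrt{2\lambda}$.
Make each system stationary by a uniform translation, and lift it
periodically to $\R^d$. Couple the two systems so that their target
measures agree on the cube $\mathsf Q=(0,L)^d$.

Let $\eta(x)=\dist(x,\mathsf Q^c)/L$, so that $\int\eta=cL^d$. For
$\widetilde\varpi\in\{\varpi,\varpi'\}$, with source density
$\widetilde\rho$, set
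\[
 \mathcal I(\widetilde\varpi)=\int\eta(y)|x-y|^2d\widetilde\varpi
   +\frac\lambda2\int\eta\,(\widetilde\rho-1)^2dx
   +\lambda\int\eta\,d(\nu-\widetilde\varpi_2).
\]
By stationarity, $\E\mathcal I(\varpi)=\mathsf e_L\int\eta$ and
$\E\mathcal I(\varpi')=\mathsf e_{L'}\int\eta$. The constraints on
$(\phi,\psi)$ and the inequality
$\phi-\phi^2/(2\lambda)\le\phi\widetilde\rho+\frac\lambda2(\widetilde\rho-1)^2$
give
\[
 \int\eta\Bigl(\phi-\frac{\phi^2}{2\lambda}\Bigr)dx+\int\eta\psi\,d\nu
 \le\mathcal I(\widetilde\varpi)
    +\int[\eta(x)-\eta(y)]\phi(x)\,d\widetilde\varpi,
\]
with equality for $\widetilde\varpi=\varpi$.

In the last integral, $x$ ranges over a fixed set of volume $O(L^d)$, and
$|\eta(x)-\eta(y)|\le|x-y|/L$. Also
$\E\phi(x)^2=\lambda^2\E(\rho(x)-1)^2\le2\lambda\mathsf e_L$. By
Cauchy--Schwarz and $\widetilde\rho\le2$, the expected absolute value of this
integral is at most $CL^{d-1}\sqrt\lambda\max\{\mathsf e_L,\mathsf e_{L'}\}$.
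Subtracting the two cases bounds $\mathsf e_L-\mathsf e_{L'}$. The same
argument with $(\phi',\psi')$ bounds $\mathsf e_{L'}-\mathsf e_L$.
\end{proof}

\subsection{Removing the quadratic penalty}
\begin{proof}[Proof of Theorem~\ref{thm:perfect}]
Using the optimal plan for $D$ as a competitor gives
$\cJ(1,1/\lambda,\lambda)\le\Xi$. Thus $\mathsf e_L(\lambda)\le C\log L$.
Since $\sqrt\lambda/L=1/M$, Lemma~\ref{lem:volume} with $L'\to\infty$ yields
\begin{equation}\label{eq:volume}
 \mathsf e_L(\lambda)=\mathsf e(\lambda)+o(1).
\end{equation}
It remains to compare $\mathsf e_L(\lambda)$ with $c_L$. We work on the
event $\cG=\{\Xi\le L\}$, whose complement has probability
$O(L^{-2}\log^2L)$.

\emph{Differentiating in the penalty.}
For $0<\kappa\le1/\lambda$, let $\phi=\phi_\kappa$ and
$\rho=\bar\nu-\kappa\phi$ be optimal for $\cJ(\bar\nu,\kappa,\infty)$.
This value is at most $D$, and $\langle\rho\rangle=\bar\nu$. Hence
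\begin{equation}\label{eq:apriori}
 \langle\phi\rangle=0,\qquad\langle\rho|\nabla\phi|^2\rangle\le4D,\qquad
 \kappa\langle\phi^2\rangle\le2D.
\end{equation}
By Lemma~\ref{lem:dual}, $\cJ(\bar\nu,\kappa,\infty)$ is convex in $\kappa$
with subgradient $-\frac12\langle\phi_\kappa^2\rangle$. It tends to $D$ as
$\kappa\downarrow0$, as one sees by inserting bounded Kantorovich potentials
for $D$. Therefore
\begin{equation}\label{eq:integrate}
 D-\cJ(\bar\nu,1/\lambda,\infty)
      =\frac12\int_0^{1/\lambda}\langle\phi_\kappa^2\rangle\,d\kappa.
\end{equation}

\emph{The density stays close to one.}
The function $\phi$ is $\sqrt d\,L$-Lipschitz, so $\rho$ is
$\sqrt d\,M^2/L$-Lipschitz. If $|\rho-\bar\nu|>1/4$ at some point, then
$\langle(\rho-\bar\nu)^2\rangle\ge cM^{-2d}$. On $\cG$, however,
\eqref{eq:apriori} gives $\langle(\rho-\bar\nu)^2\rangle\le2M^2/L$, and
$|\bar\nu-1|\le L^{-1/2}$. Thus, for large $L$,
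\begin{equation}\label{eq:density}
 |\rho-1|\le\tfrac12,\qquad\langle|\nabla\phi|^2\rangle\le8D
 \qquad\text{on }\cG.
\end{equation}
At $\kappa=1/\lambda$, add $\lambda(1-\bar\nu)$ to $\phi$ and subtract it
from $\psi$. The new pair satisfies $\phi=\lambda(1-\rho)$ and
$\psi(Y_j)\le-\phi(Y_j)\le\lambda/2$. So it meets the optimality conditions
for $\cJ(1,1/\lambda,\lambda)$, and
\begin{equation}\label{eq:zero}
 \cJ(1,1/\lambda,\lambda)=\cJ(\bar\nu,1/\lambda,\infty)
            +\tfrac\lambda2(\bar\nu-1)^2\qquad\text{on }\cG.
\end{equation}
The last term has expectation $\lambda L^{-d}=o(1)$.

\emph{Linearizing the potential.}
For $k=2\pi j/L$ with $j\in\Z^d\setminus\{0\}$, write
$\hat\phi_k=\langle\phi e^{-ik\cdot x}\rangle$ and
$\hat\nu_k=L^{-d}\int e^{-ik\cdot x}d\nu$. The map $x-\frac12\nabla\phi$ sends
$\rho\,dx$ to $\nu$, and
$\rho\nabla\phi=\nabla(\bar\nu\phi-\frac\kappa2\phi^2)$. Taylor expansion of
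$e^{-ik\cdot(x-\nabla\phi/2)}$, integration by parts, and~\eqref{eq:apriori}
give
\[
 \hat\nu_k=-\bigl(\kappa+\bar\nu|k|^2/2\bigr)\hat\phi_k+O(|k|^2D).
\]
On $\cG$ we have $|\hat\phi_k|\le CL\sqrt D$ by~\eqref{eq:density}, so
$|\bar\nu-1||\hat\phi_k|\le C\Xi$. It follows that
\[
 \hat\phi_k=-\frac{\hat\nu_k}{\kappa+|k|^2/2}+O(\Xi).
\]
We use this for $|j|\le J=(\log L)^3$. By~\eqref{eq:density}, the remaining
modes contribute at most $CL^2D/J^2$ to $\langle\phi^2\rangle$. Substituting
in~\eqref{eq:integrate} and using $1/\lambda=M^2/L^2$, we obtain on $\cG$
\[
 D-\cJ(\bar\nu,1/\lambda,\infty)
 =S+O\Bigl(M^2J^d\Bigl[\frac{\Xi^2}{L^2}+\frac{\Xi^{3/2}}L\Bigr]
              +\frac{M^2\,\Xi}{J^2}\Bigr),
\]
where
\[
 S=\sum_{0<|j|\le J}|\hat\nu_k|^2\Bigl(\frac1{|k|^2}-\frac1{|k|^2+2/\lambda}\Bigr).
\]
The error has expectation $o(1)$ by Lemma~\ref{lem:average}.

We have $\E|\hat\nu_k|^2=2L^{-d}$ and $\E|\hat\nu_k|^4\le CL^{-2d}$. So $S$,
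$D$, and $\cJ(1,1/\lambda,\lambda)$ have second moments bounded by a power
of $\log L$, and $\cG^c$ contributes $o(1)$ to their expectations. With
\eqref{eq:volume} and~\eqref{eq:zero}, this gives
\[
 c_L=\mathsf e(\lambda)+2L^{2-d}\sum_{0<|j|\le J}
   \Bigl(\frac1{4\pi^2|j|^2}-\frac1{4\pi^2|j|^2+2M^2}\Bigr)+o(1).
\]
For $d=2$, extending the sum to all $j\ne0$ adds $O(M^2/J^2)=o(1)$. For
$d\ge3$, the middle term tends to zero.

Finally, let $d\ge3$ and fix any $\lambda'>0$. Since
$\frac12(\rho-1)^2\le1-\rho$ for $0\le\rho\le1$, \eqref{eq:budget} and
\eqref{eq:hard} give $\mathsf e(\lambda')\le\mathsf b(2\lambda')$. In
\eqref{eq:hard}, use the optimal plan for $D$ multiplied by
$\min\{1,1/\bar\nu\}$. Its expected cost per unit volume is at most
$c_L+\lambda'\E|\bar\nu-1|$, so $\mathsf b(2\lambda')\le\liminf_Lc_L$.
Hence $\limsup_Lc_L\le\sup\mathsf b\le\liminf_Lc_L$.
\end{proof}

\section{Mean-cost formulas}\label{sec:constants}
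We first pass from Poisson to fixed sample sizes. The ratio $C_n^{(d)}/n$ is
nonincreasing in $n$. Indeed, an empirical measure is the average of its
leave-one-out versions, and $W_2^2$ is jointly convex. For
$N_\pm\sim\Pois(n\pm n^{2/3})$, Poisson tail bounds therefore give
\begin{equation}\label{eq:depoisson}
 \frac{\E C_{N_+}^{(d)}-o(1)}{1+n^{-1/3}}\le C_n^{(d)}
     \le\frac{\E C_{N_-}^{(d)}}{1-2n^{-1/3}}\qquad(n\to\infty).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Combine Theorem~\ref{thm:perfect}, Proposition~\ref{prop:sup}, and
\eqref{eq:depoisson}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
The planar budget problem is the case of Theorem~\ref{thm:gas} in which
$\cA_1=[0,2\lambda]$ with $\mu_1=da/\lambda$, the space $\cA_2$ is a point of
mass one, and $w=a$. The lowest height $t$ of a particle of the second
species is exponential with rate $\pi$. Given $t$, no constraint is violated
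with probability $\exp\{-\pi(2\lambda-t)_+^2/(2\lambda)\}$. Substituting
$t=\lambda+r$ gives
\[
 Z=\int_0^\infty\pi e^{-\pi t-\pi(2\lambda-t)_+^2/(2\lambda)}dt
  =e^{-3\pi\lambda/2}\Bigl(\pi\int_{-\lambda}^\lambda
           e^{-\pi r^2/(2\lambda)}dr+e^{-\pi\lambda/2}\Bigr).
\]
Consequently
\begin{equation}\label{eq:e-exact}
 \mathsf e(\lambda)=\frac{3\lambda}2+\frac1\pi\log Z
   =\frac1{2\pi}\log(2\pi^2\lambda)+o(1)\qquad(\lambda\to\infty).
\end{equation}
Next, let $\zeta_j=4\pi^2|j|^2$ for $j\in\Z^2\setminus\{0\}$, and write
$h=h_{\T^2}$. By~\eqref{eq:h}, as $s\to\infty$,
\[
 \sum_j\Bigl(\frac1{\zeta_j}-\frac1{\zeta_j+s}\Bigr)
 =\int_0^\infty se^{-st}\sum_j\frac{e^{-t\zeta_j}}{\zeta_j}\,dt
 =\frac{\log s+\gamma}{4\pi}+h+o(1).
\]
Insert this with $s=2M^2$, together with~\eqref{eq:e-exact}, into
Theorem~\ref{thm:perfect}. Since $\lambda M^2=L^2$,
\[
 c_L=\frac{\log L^2}{2\pi}+\frac{\gamma+\log4\pi^2}{2\pi}+2h+o(1).
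\]
By~\eqref{eq:depoisson}, the same formula holds for $C_n^{(2)}$ with $n$ in
place of $L^2$. Comparison with~\eqref{eq:Xu} identifies $\beta$.

It remains to evaluate $h$. Taking the Mellin transform in~\eqref{eq:h} gives
\begin{equation}\label{eq:mellin}
 \lim_{s\downarrow1}\Bigl\{\sum_j\zeta_j^{-s}-\frac1{4\pi(s-1)}\Bigr\}
     =h+\frac\gamma{4\pi}.
\end{equation}
By Kronecker's first limit formula~\cite{Siegel}, the left side equals
$\{\gamma-\log(4\pi\eta(i)^2)\}/(2\pi)$, where Dedekind's function takes the
value $\eta(i)=\Gamma(1/4)/(2\pi^{3/4})$. This gives the stated constant.
\end{proof}

The formula on the torus does not rely on~\eqref{eq:Xu}. Using
\eqref{eq:Xu}, we obtain the constant on other surfaces.

\begin{corollary}
On the unit square and on the round sphere of unit area,
$C_n^\Omega-(\log n)/(2\pi)$ converges, respectively, to
\[
 \frac13+\frac1\pi\Bigl(\gamma+\log\frac{4\pi^{3/2}}{\Gamma(1/4)^2}\Bigr)
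 \qquad\text{and}\qquad\frac{2\gamma-1+\log\pi}{2\pi}.
\]
\end{corollary}
\begin{proof}
The constant for the square exceeds that for the torus by
$\frac13+\frac{\log2}\pi$~\cite[Section~5.1]{Xu}. The sphere has eigenvalues
$4\pi l(l+1)$ with multiplicity $2l+1$, so the limit in~\eqref{eq:mellin} is
$(2\gamma-1-\log4\pi)/(4\pi)$.
\end{proof}

\section{Evaluating the gas on a line}\label{sec:line}
We now take $d=3$. Multiplying positions by $\pi^{1/3}$ and heights by
$\pi^{2/3}$ gives the process $(b_j,t_j)$ unit intensity. We use this
normalization throughout the section. Theorem~\ref{thm:all} becomes
\begin{equation}\label{eq:scaled}
 \pi^{2/3}\beta_3=\lim_{\ell\to\infty}\frac1\ell\log\E e^{\int_0^\ell H}.
\end{equation}

\subsection{The law of the envelope}
Let $u(x)=b_j-x$, where $j$ attains the minimum defining $H(x)$. Then
$H'=-2u$, and $u$ has slope $-1$ between upward jumps. A path on $[0,\ell]$
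is determined by $H(0)$, $u(0)$, the jump times $x_1<\dots<x_k$, and the jump
sizes $r_1,\dots,r_k>0$. Let $\mathsf m$ be the measure
$\sum_{k\ge0}\prod_{i\le k}2r_i\,dr_i\,dx_i$ on the jump data.

\begin{lemma}\label{lem:envelope}
The law of $(H,u)$ on $[0,\ell]$ is
\[
 \exp\Bigl\{-\tfrac23H(0)^{3/2}-\tfrac23H(\ell)^{3/2}-\int_0^\ell(H+u^2)\Bigr\}
  \1_{\{H>u^2\text{ on }[0,\ell]\}}\,dH(0)\,du(0)\,d\mathsf m .
\]
Given this path, the points that do not contribute to it form a
unit-intensity Poisson process on the set of $(b,t)$, $t>0$, whose parabolas
lie above $H$ on $[0,\ell]$.
\end{lemma}
\begin{proof}
Let $(b_i,t_i)$, $0\le i\le k$, be the points forming the envelope, in
increasing order of $b_i$. By the multivariate Mecke
formula~\cite[Chapter~4]{LP}, their law is $e^{-\mathsf a}\prod_idb_i\,dt_i$.
Here $\mathsf a$ is the area of the set of $(b,t)$, $t>0$, whose parabolas
go below $H$ somewhere on $[0,\ell]$. The same formula gives the last
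assertion.

The conditions $t_i>0$ say that $H>u^2$. Two successive parabolas meet at
$x_i$, so
\[
 t_i=t_{i-1}+b_{i-1}^2-b_i^2+2r_ix_i,\qquad r_i=b_i-b_{i-1}.
\]
Hence $\prod_idb_i\,dt_i=dH(0)\,du(0)\,d\mathsf m$.

For fixed $b$, the function $x\mapsto H(x)-(b-x)^2$ is concave, with
derivative $2(b-x-u(x))$. The maximum of its positive part is the initial
value plus the total increase. Integrating over $b$ gives
\[
 \mathsf a=\tfrac43H(0)^{3/2}+\int_0^\ell\!\int_{u}^{\sqrt H}2(v-u)\,dv\,dx
  =\tfrac43H(0)^{3/2}+\int_0^\ell(\sqrt H-u)^2dx.
\]
Finally, $(\sqrt H-u)^2=H+u^2+(\frac23H^{3/2})'$.
\end{proof}

\subsection{The quartic oscillator}
The weight $e^{\int H}$ in~\eqref{eq:scaled} cancels the factor
$e^{-\int H}$ in Lemma~\ref{lem:envelope}. What remains involves $H$ only
through the endpoint terms and the constraint. The next lemma provides a
positive eigenfunction of the transfer operator for $u$. Write
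$q(u)=u^2+\alpha_\star$.

\begin{lemma}\label{lem:f}
The number $\alpha_\star$ exists and is unique. The functions
in~\eqref{eq:f} satisfy
\begin{equation}\label{eq:eigen}
 f>0,\qquad F(u)=\int_0^\infty rf(u+r)\,dr,\qquad f'+qf=2F.
\end{equation}
Moreover, $F/f$ is bounded on every half-line $[a,\infty)$,
\begin{equation}\label{eq:fbounds}
 |f'/f|\le C(1+u^2),\qquad f(u)\ge ce^{-|u|^3/2},
\end{equation}
and both $f(u)f(-u)$ and $F'(u)f(-u)$ decay exponentially as $|u|\to\infty$.
\end{lemma}
\begin{proof}
The lowest eigenvalue of $\mathsf H_\alpha$ is continuous and strictly
increasing in $\alpha\ge0$, and it tends to infinity. It is negative at
$\alpha=0$: a trial function whose square is the normal density of mean $-1$
and variance $1/4$ has energy $1+43/64-3$. This proves the first assertion.
Since the potential tends to infinity, $\Psi$ and $\Psi'$ decay faster than
any exponential.

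Substituting $F=e^{-\frac12\int_0^uq}\Psi$ into
$\Psi''=(q^2/4+\frac32q')\Psi$ gives
\begin{equation}\label{eq:first}
 f=F''=q'F-qF'=e^{-\frac12\int_0^uq}\bigl(q'\Psi-q\Psi'+\tfrac12q^2\Psi\bigr).
\end{equation}
Differentiating, and using $q''=2$, yields $f'+qf=2F$. By~\eqref{eq:first},
$e^{\int_0^uq}f\to0$ as $u\to-\infty$. Therefore
\begin{equation}\label{eq:positive}
 f(u)=2\int_{-\infty}^uF(v)\,e^{-\int_v^uq}\,dv>0.
\end{equation}
As $F$ and $F'$ vanish at $+\infty$, integrating $F''=f$ twice
completes~\eqref{eq:eigen} and shows that $F'<0$.

Now~\eqref{eq:first} gives $F/f\le1/(2u)$ for $u>0$. Restricting
\eqref{eq:positive} to $[u-1,u]$ gives $f\ge cF/(1+u^2)$. This implies the
first bound in~\eqref{eq:fbounds}, and the second for $u\le0$. For $u\ge0$,
the second follows from $f'\ge-qf$. In the two products, the factors
$e^{\pm\frac12\int_0^uq}$ cancel because $q$ is even.
\end{proof}

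\subsection{The free energy}\label{subsec:free}
Consider the Markov process $u(x)$ that decreases at unit speed and jumps
from $u$ to $u+r$ at rate $2rf(u+r)/f(u)\,dr$. Its total jump rate is
$2F/f=q+f'/f$. This is bounded on half-lines $[a,\infty)$, so the process
does not explode. Multiplying the jump rates and the holding probabilities
shows that, given $u(0)$, its law on $[0,\ell]$ is
\begin{equation}\label{eq:doob}
 \frac{f(u(\ell))}{f(u(0))}\,e^{-\alpha_\star\ell-\int_0^\ell u^2}\,d\mathsf m .
\end{equation}
Let $\QQ$ be its law when $u(0)$ has density $f(u)f(-u)/\mathcal N$, where
$\mathcal N$ is the normalizing constant. By~\eqref{eq:doob}, $\QQ$
restricted to $[0,\ell]$ is invariant under $u\mapsto-u(\ell-\cdot)$. Hence
$u(\ell)$ has the same law as $-u(0)$, and $\QQ$ is stationary.

Combining Lemma~\ref{lem:envelope} with~\eqref{eq:doob} gives
\begin{equation}\label{eq:tilt}
 e^{\int_0^\ell H}d\PP=\mathcal Ne^{\alpha_\star\ell}\,\Upsilon\,dH(0)\,d\QQ,
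 \qquad
 \Upsilon=\frac{e^{-\frac23H(0)^{3/2}-\frac23H(\ell)^{3/2}}}{f(-u(0))f(u(\ell))}
       \1_{\{H>u^2\text{ on }[0,\ell]\}},
\end{equation}
where $H(x)=H(0)-2\int_0^xu$. We show that $\Upsilon$ does not affect the
exponential rate.

\begin{lemma}\label{lem:good}
The events
$\cG_\ell=\{\sup_{x\le\ell}|u(x)|\le\ell^{1/4},\ \sup_{x\le\ell}|\int_0^xu|\le\ell^{3/5}\}$
satisfy $\QQ(\cG_\ell)\to1$.
\end{lemma}
\begin{proof}
For $x\in[k,k+1]$ we have $u(k)-1\le u(x)\le u(k+1)+1$. The stationary law
has exponential tails, so the first condition holds with probability tending
to one.

The measure $\mathsf m$ is unchanged by vertical shifts of the path. By
\eqref{eq:doob}, the process started at $u(0)-\theta$ and then shifted by
$\theta$ has likelihood ratio
\[
 \exp\Bigl(2\theta\int_0^xu-\theta^2x\Bigr)
   \frac{f(u(x)-\theta)\,f(u(0))}{f(u(x))\,f(u(0)-\theta)}
\]
on $[0,x]$. This is therefore a positive martingale of mean one. Take
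$\theta=\pm\ell^{-1/2}$. By Doob's inequality, both martingales stay below
$\ell$ with probability at least $1-2/\ell$. When $\sup|u|\le\ell^{1/4}$,
the quotient involving $f$ is bounded below by a constant, by
\eqref{eq:fbounds}. Then $\sup_x|\int_0^xu|\le C\sqrt\ell\log\ell$.
\end{proof}

\begin{proof}[Proof of the formula for $\beta_3$ in Theorem~\ref{thm:three}]
The second bound in~\eqref{eq:fbounds} and the constraint $H>u^2$ give
$\Upsilon\le Ce^{-H(0)^{3/2}/6}$. So
$\E e^{\int_0^\ell H}\le Ce^{\alpha_\star\ell}$.

For the lower bound, restrict~\eqref{eq:tilt} to $\cG_\ell$ and to
$H(0)\in[3\ell^{3/5},3\ell^{3/5}+1]$. There
$u^2<\ell^{3/5}\le H\le6\ell^{3/5}$. The first bound in~\eqref{eq:fbounds}
gives $f(u)\le e^{C(1+|u|^3)}$, and therefore
\begin{equation}\label{eq:Upsilon}
 \Upsilon\ge e^{-C\ell^{9/10}}.
\end{equation}
By Lemma~\ref{lem:good}, the limit in~\eqref{eq:scaled} equals $\alpha_\star$.
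\end{proof}

\subsection{The law of an edge}
We identify the law of an edge by perturbing the cost in one direction. Fix
a continuous function $\chi$ with $|\chi|\le1$, and let
$\bar\chi=\E_\QQ\chi(u(0))$. For $0<\varepsilon\le1/2$, put
\[
 H_\varepsilon(x)=\min_j\{t_j+(b_j-x)^2+\varepsilon\chi(b_j-x)\}.
\]

\begin{lemma}\label{lem:perturb}
We have
$\liminf_{\ell\to\infty}\ell^{-1}\log\E e^{\int_0^\ell H_\varepsilon}
\ge\alpha_\star+\varepsilon\bar\chi-C\varepsilon^2$.
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the set of $x\in[0,\ell]$ at which a second parabola lies
within $2\varepsilon$ of $H(x)$. Off $\mathcal B$ the perturbation does not
change the minimizing parabola. Hence
\[
 H_\varepsilon\ge H+\varepsilon\chi(u)-2\varepsilon\1_{\mathcal B}.
\]
We bound the expected length of $\mathcal B$ given the envelope.

A parabola of the envelope separates from $H$ with slope at least $2r_i$
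after the switch at $x_i$, and likewise before it. These parabolas
contribute at most $2\varepsilon\sum_i1/r_i$ to $|\mathcal B|$.

For the other parabolas, take $x\in[1,\ell-1]$ and let
$U_x=\sup_{[x-1,x+1]}|u|$. Suppose such a parabola, with vertex at $b$, is
within $2\varepsilon$ of $H(x)$. If $|b-x|>U_x+2$, its gap to $H$ decreases at
rate at least $2$ on one side of $x$, and becomes negative within distance
one. This is impossible. So these parabolas correspond to a region of area
at most $4\varepsilon(U_x+2)$. By Lemma~\ref{lem:envelope}, the conditional
expectation of $|\mathcal B|$ is at most
\[
 \mathsf B=2+2\varepsilon\sum_i\frac1{r_i}
            +4\varepsilon\int_1^{\ell-1}(U_x+2)\,dx .
\]
Stationarity gives $\E_\QQ U_x\le C$ and
\[
 \E_\QQ\sum_i\frac1{r_i}=\frac{2\ell}{\mathcal N}\int f(-u)|F'(u)|\,du\le C\ell.
\]
Thus $\E_\QQ\mathsf B\le2+C\varepsilon\ell$.

Apply Jensen's inequality conditionally on the envelope, then use
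\eqref{eq:tilt} and~\eqref{eq:Upsilon}. This gives
\[
 \E e^{\int_0^\ell H_\varepsilon}\ge\mathcal Ne^{\alpha_\star\ell-C\ell^{9/10}}\,
  \E_\QQ\Bigl[\1_{\cG_\ell}
    \exp\Bigl(\varepsilon\int_0^\ell\chi(u)-2\varepsilon\mathsf B\Bigr)\Bigr].
\]
A second application of Jensen's inequality, under
$\QQ(\,\cdot\mid\cG_\ell)$, proves the claim, because $\QQ(\cG_\ell)\to1$.
\end{proof}

\begin{proof}[Proof of the edge law in Theorem~\ref{thm:three}]
Fix a unit vector $v$, and consider the cost
\[
 c(z)=|z|^2+\pi^{-2/3}\varepsilon\chi(\pi^{1/3}z\cdot v).
\]
After a rotation it has the form $c_\omega$. Rescale the torus to have
volume $n$. Any perfect matching has total $c$-cost at least
$n\lambda-G$, where $G$ is the optimal gain for $\lambda-c$. The two samples
can be coupled with Poisson processes by changing $O(\sqrt n)$ points on
average. So the cutting estimate gives
$\lambda-\E G/n\to\mathsf b_\omega(\lambda)$.

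Apply this to the matching that is optimal for the unperturbed cost. It is
almost surely unique, so by exchangeability its expected $c$-cost is
$n\E c(\Delta_n)$. Take the supremum over $\lambda$, and use
Proposition~\ref{prop:sup} and Lemma~\ref{lem:perturb}. After multiplying by
$\pi^{2/3}$, we obtain
\[
 \pi^{2/3}\beta_3+\varepsilon\liminf_n\E\chi(\pi^{1/3}\Delta_n\cdot v)
   \ge\alpha_\star+\varepsilon\bar\chi-C\varepsilon^2 .
\]
The first terms on the two sides cancel. Divide by $\varepsilon$, let
$\varepsilon\downarrow0$, and repeat with $-\chi$. This shows that
$\E\chi(\pi^{1/3}\Delta_n\cdot v)\to\bar\chi$ for every $v$ and $\chi$. The
Cram\'er--Wold theorem completes the proof.
\end{proof}

\appendix
\section{The differential identity}\label{app:forest}
\begin{proof}[Proof of Lemma~\ref{lem:diff}]
We split $\cD$ into one term for each matching, and show that this term
detects whether the matching is optimal.

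\emph{Expanding the determinant.}
Expansion along the diagonal gives
\[
 \cD(\xi)=\sum_{|I|=|J|}(-1)^{|J|}A^{m+n-2|J|}(\det\xi_{IJ})^2
      \prod_{i\notin I}\xi_{i\bullet}\prod_{j\notin J}\xi_{\bullet j}.
\]
View a matching as a bijection $\sigma:J\to I$. Expanding one of the two
factors $\det\xi_{IJ}$ yields $\cD=\sum_\sigma A^{m+n-2|J|}P_\sigma$, where
\[
 P_\sigma(\xi)=\prod_{j\in J}\xi_{\sigma(j)j}\cdot
    \det(-\xi_{\sigma(l)j})_{l,j\in J}\cdot
    \prod_{i\notin I}\xi_{i\bullet}\prod_{j\notin J}\xi_{\bullet j}.
\]
It suffices to prove that, on $\cO$,
\begin{equation}\label{eq:one}
 P_\sigma(\partial)V=\sum_{I'\supset I,\,J'\supset J}(-1)^{m+n-|I'|-|J'|}
      \,\1\{\sigma\text{ is optimal for }W_{I'J'}\}.
\end{equation}
Indeed, for almost every $W$ each submatrix has a unique optimal matching, so
summing~\eqref{eq:one} over $\sigma$ gives $A^{m+n}\Phi$.

Column $j$ of the matrix $(-\xi_{\sigma(l)j})$ has sum
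$-\xi_{\bullet j}+\sum_{i\notin I}\xi_{ij}$. The directed matrix-tree
theorem~\cite{Chaiken} therefore gives
\[
 \det(-\xi_{\sigma(l)j})_{l,j\in J}
   =\sum_p\ \prod_{j:\,p(j)\ne0}\xi_{p(j)j}\prod_{j:\,p(j)=0}(-\xi_{\bullet j}).
\]
The sum is over \emph{forests}, meaning maps $p:J\to\{0\}\cup[m]$ such that
iterating $j\mapsto\sigma^{-1}(p(j))$ from any starting point reaches some $j$
with $p(j)\notin I$. In particular, $p(j)\ne\sigma(j)$.

\emph{Derivatives select faces.}
For $\varphi\in C_c^\infty(\cO)$, introduce the slacks
$g_{ij}=s_i+t_j-W_{ij}$, so that
\[
 \int V\varphi\,dW=\int_{[0,R]^{m+n}\times[0,\infty)^{mn}}
            \varphi\bigl((s_i+t_j-g_{ij})_{ij}\bigr)\,ds\,dt\,dg .
\]
Move the derivatives from $V$ onto $\varphi$. The symbols $\xi_{ij}$,
$\xi_{i\bullet}$, and $\xi_{\bullet j}$ then act on the integrand as
$\partial/\partial g_{ij}$, $-\partial/\partial s_i$, and
$-\partial/\partial t_j$. Integrating out that coordinate gives the rules
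\[
 \xi_{ij}\mapsto-[g_{ij}=0],\qquad
 \xi_{i\bullet}\mapsto[s_i=0]-[s_i=R],\qquad
 \xi_{\bullet j}\mapsto[t_j=0]-[t_j=R],
\]
where a bracket denotes restriction to a face. For each forest, the
corresponding term of $P_\sigma$ involves every coordinate at most once, so
the rules apply to all its factors.

A face on which $g_{ij}=0$ and either $s_i=R$ or $t_j=R$ has $W_{ij}\ge R$,
and contributes nothing. The remaining faces are indexed by
$I'\supset I$, $J'\supset J$, and a forest $p$ with values in $\{0\}\cup I'$.
They are defined by the following conditions:
\begin{itemize}
\item $s_i=0$ for $i\in I'\setminus I$, and $t_j=0$ for $j\in J'\setminus J$;
\item $s_i=R$ for $i\notin I'$, and $t_j=R$ for $j\notin J'$;
\item for $j\in J$: $g_{\sigma(j)j}=0$, and either $p(j)=0$ and $t_j=0$, or
$p(j)\ne0$ and $g_{p(j)j}=0$.
\end{itemize}
The third item produces $2|J|$ minus signs, so such a face has sign
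$(-1)^{m+n-|I'|-|J'|}$.

Each face has dimension $mn$. Starting at the roots of $p$, the entries
$W_{p(j)j}$ and $W_{\sigma(j)j}$ successively determine $t_j$ and
$s_{\sigma(j)}$. The other entries then determine the free slacks. Thus the
map from the face to $W$ is injective and triangular, with Jacobian $\pm1$.
To prove~\eqref{eq:one}, it remains to show the following. For fixed $I',J'$,
the images of these faces tile, within $\cO$ and up to null sets, the set
where $\sigma$ is optimal for $W_{I'J'}$.

\emph{The tiling.}
Fix $W\in\cO$. Let $\mathcal C$ be the set of nonnegative
$(s,t)\in\R^{I'}\times\R^{J'}$ that vanish outside $I$ and $J$ and satisfy
$s_i+t_j\ge W_{ij}$, with equality on the pairs of $\sigma$. By linear
programming duality, $\sigma$ is optimal for $W_{I'J'}$ exactly when
$\mathcal C$ is nonempty. The bounds $s_i,t_j\le R$ hold automatically on
$\mathcal C$, as do the constraints involving rows outside $I'$ or columns
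outside $J'$. A point of a face above $W$ gives a point of $\mathcal C$.

Conversely, suppose $\mathcal C$ is nonempty, and choose
$(s,t)\in\mathcal C$ minimizing $\sum_jt_j$. Call $j\in J$ a root if $t_j=0$,
or if $g_{ij}=0$ for some $i\in I'\setminus I$. Draw an arrow from $j$ to
$l\ne j$ if $g_{\sigma(l)j}=0$. Let $J_0$ be the set of $j$ with no directed
path to a root. If $J_0$ were nonempty, we could lower $t_j$ and raise
$s_{\sigma(j)}$ for all $j\in J_0$ by the same small amount without leaving
$\mathcal C$. Hence $J_0$ is empty. Shortest paths to the roots define a
forest $p$ whose face contains $(s,t,g)$.

Finally, let $(s,t,g)$ be any point above $W$ on one of the faces, and let
$(s',t')\in\mathcal C$. Then $t_j\le t_j'$ at every root of $p$. If
$p(j)=\sigma(l)$ and $t_l\le t_l'$, then
\[
 t_j=W_{\sigma(l)j}-W_{\sigma(l)l}+t_l\le W_{\sigma(l)j}-s'_{\sigma(l)}\le t_j' .
\]
By induction, $t\le t'$. So $(s,t,g)$ is determined by $W$. A matrix in the
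images of two distinct faces therefore comes from their intersection, which
has lower dimension.
\end{proof}

\section{Transport estimates}\label{app:inputs}
\subsection{Duality}
\begin{proof}[Proof of Lemma~\ref{lem:dual}]
We have $m\phi-\frac\kappa2\phi^2\le\phi\rho+(\rho-m)^2/(2\kappa)$, with
equality when $\rho=m-\kappa\phi$. This gives weak duality, and shows that the
stated conditions imply optimality.

Given the numbers $\psi(Y_j)\le\tau$, define $\phi$ by the formula in the
lemma and put $\rho=m-\kappa\phi\ge0$. The dual objective becomes a function
of these finitely many numbers, and it tends to $-\infty$ at infinity. It is
continuously differentiable, because ties in the minimum over $j$ occur on a
null set. Its $j$th partial derivative is $E_j$ minus the $\rho$-mass of the
region where $j$ attains that minimum. At a maximizer this derivative is
nonnegative, and it vanishes unless $\psi(Y_j)=\tau$. Sending each region to
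its $Y_j$ gives the required plan. Where $\rho>0$, this map is
$x\mapsto x-\frac12\nabla\phi(x)$ almost everywhere.
\end{proof}

\subsection{Averaging and moments}
We use the following averaging identity~\cite[Theorem~2]{Xu}. Let $\mu$ be a
probability measure and $c_1,\dots,c_N\in L^1(\mu)$. Let the $X_i$ be
independent with law $\mu$, and let $(W_1,\dots,W_N)$ be uniform on the
probability simplex. Then
\begin{equation}\label{eq:averaging}
 \E\min_{\sigma\in S_N}\sum_ic_{\sigma(i)}(X_i)
 =N\,\E\inf\Bigl\{\int\sum_jc_j\theta_j\,d\mu:\
     \theta_j\ge0,\ \sum_j\theta_j=1,\ \int\theta_j\,d\mu=W_j\Bigr\}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:average}]
\emph{The mean and second moment of $D$.}
Condition on $\nu$ having $n\ge1$ atoms. Then
$D=L^{2-d}S\,W_2^2(dx,\eta)$, where $S=\sum_jE_j$ and
$\eta=\sum_jW_j\delta_{Y_j/L}$ is a probability measure on $\T^d$. The weights
$W_j=E_j/S$ are uniform on the simplex and independent of $S$. Since
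$\E S=n$, \eqref{eq:averaging} gives $\E D=c_L$.

For the second moment we follow~\cite[Appendix~D.1]{Xu}. Smooth $\eta$ by the
heat flow for time $t=n^{-2/d}$, at transport cost $O(t)$. Peyre's
inequality~\cite{Peyre} states that
$W_2^2(dx,\eta')\le4\|\eta'-dx\|_{\dot H^{-1}}^2$ for every probability
measure $\eta'$. With $\zeta_k=4\pi^2|k|^2$, it gives
\[
 W_2^2(dx,\eta)\le Ct+8\Bigl\|\sum_jW_j\Theta(Y_j/L)\Bigr\|_{\ell^2}^2,\qquad
 \Theta(y)=\bigl(\zeta_k^{-1/2}e^{-t\zeta_k}e^{2\pi ik\cdot y}\bigr)_{k\in\Z^d\setminus\{0\}}.
\]
The vectors $\Theta(Y_j/L)$ are independent and centered, and
$\|\Theta\|^2\le Cn^{1-2/d}\log(en)$. Expanding the fourth power and using
$\E(\sum_jW_j^2)^2\le Cn^{-2}$ gives
$\E W_2^4(dx,\eta)\le Cn^{-4/d}\log^2(en)$. Since $\E S^2=n(n+1)$, averaging
over $n$ gives $\E D^2\le C(\log L)^2$. Also $\E(\bar\nu-1)^4\le CL^{-2d}$,
which completes the bound on $\E\,\Xi^2$.

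\emph{A Poisson form of the averaging identity.}
Fix $n$ targets with bounded gain functions $w_1,\dots,w_n$, and let the
sources be Poisson with a finite intensity measure $\mu$. We claim that
\begin{equation}\label{eq:poisson}
 \E G=\E\sup\Bigl\{\int\sum_jw_j\theta_j\,d\mu:\
      \theta_j\ge0,\ \sum_j\theta_j\le1,\ \int\theta_j\,d\mu\le E_j\Bigr\}.
\end{equation}
For large $N$, complete $\mu/N$ to a probability measure by adding a dummy
atom, and add $N-n$ dummy targets. Give real pairs the cost $-(w_j)_+$ and all
other pairs the cost zero. Partial matchings and partial allocations can be
completed without increasing this cost. So~\eqref{eq:averaging} is
\eqref{eq:poisson} with a binomial source process and with capacities $NW_j$.
As $N\to\infty$, the source process converges in total variation to the
Poisson process, and $(NW_j)_{j\le n}$ converges in law to $(E_j)_{j\le n}$.
The gain $G$ is bounded, and the supremum is bounded and continuous in the
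capacities. This proves~\eqref{eq:poisson}.

\emph{The two partial problems.}
Apply~\eqref{eq:poisson} on $\T_L$, conditionally on the target positions.
In the budget problem, using source density $\rho(x)\le2$ at $x$ yields total
budget at most
\[
 \int_{2\lambda-\lambda\rho}^{2\lambda}\frac{a\,da}\lambda
   =\frac\lambda2+\lambda\rho-\frac\lambda2(\rho-1)^2,
\]
with equality when the largest budgets are used. The minimizer defining
$\cJ(1,1/\lambda,\lambda)$ satisfies $\rho\le2$ by Lemma~\ref{lem:dual}, and
$\E\nu(\T_L)=L^d$. Hence $\frac32\lambda-L^{-d}\E G=\mathsf e_L(\lambda)$, and
the cutting estimate gives~\eqref{eq:budget}. For unit-intensity sources and
gain $2\lambda-\dist^2$, the same argument gives~\eqref{eq:hard}.
\end{proof}

\end{document}
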